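# The interior problem and the union problem for sets of uniqueness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every set of multiplicity for trigonometric series contains a compact set of multiplicity, and that a countable union of Borel sets of uniqueness is a set of uniqueness. This solves the interior problem and the union problem of classical uniqueness theory. We also show that de la Vallée Poussin's theorem holds with an arbitrary set of uniqueness as the exceptional set.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$. Convergence of a trigonometric series $S=\sum c_ne^{inx}$ means convergence of the symmetric sums $S_N(x)=\sum_{|n|\le N}c_ne^{inx}$. A set $E\subset\mathbb T$ is a *set of uniqueness* (U-set) if only the zero series converges to $0$ everywhere outside $E$. Otherwise it is a *set of multiplicity* (M-set).

Menshov found a compact M-set of measure zero in 1916. So a series can converge almost everywhere to an integrable function without being its Fourier series. Kozma and Olevskiĭ [KO] showed that this happens even for series with only positive frequencies, and discussed how large the exceptional set must then be. We determine, for general trigonometric series, exactly which exceptional sets allow this phenomenon.

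### Previous results

Compact U-sets are characterized in terms of pseudofunctions; see (R) below. For other sets two basic questions have remained open, going back to Bary's work in the 1920s [Ba27].

* **The interior problem.** Does every Borel M-set contain a compact M-set?
* **The union problem.** Is the union of two, or countably many, Borel U-sets a U-set?

See [Ba64, Ch. XIV], [KL] and [Ke]. To my knowledge both were open even for $G_\delta$ sets. The best previous results that I know are the following.

* Bary [Ba27] proved that a countable union of closed U-sets is a U-set.
* Kholshchevnikova and Carlet–Debs [CD] extended this to U-sets that are relatively closed in their union. Their results cover two disjoint $G_\delta$ U-sets, and two U-sets one of which is both $F_\sigma$ and $G_\delta$. See [KL] and [Kh00].
* Kechris–Louveau [KL] and Debs–Saint Raymond [DS] proved the *calibration theorem*: after countably many closed U-sets are removed from a compact M-set, the remainder contains a compact M-set. Debs and Saint Raymond also proved that Borel U-sets are meager.
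* De la Vallée Poussin proved that a series converging outside a countable set to a finite integrable function is its Fourier series. Extensions to closed exceptional sets go back to Privalov (see [Ba64, Ch. XIV]). See also [Kh96] for finite unions of $H$-sets.

### New results

**Theorem A.** *Every M-set contains a compact M-set.*

No regularity of the set is assumed.

**Theorem B.** *If $B_1,B_2,\dots$ are Borel U-sets and $E$ is any U-set, then $E\cup\bigcup_nB_n$ is a U-set. Also, every countable union of coanalytic U-sets is a U-set.*

Some definability is necessary here, since a Bernstein set and its complement are both U-sets.

**Theorem C.** *Let $E$ be any U-set. If a trigonometric series converges everywhere outside $E$ to a finite-valued function $f\in L^1(\mathbb T)$, then it is the Fourier series of $f$.*

These follow from two independent theorems. Let $PF$ be the space of *pseudofunctions*, that is, distributions $S$ on $\mathbb T$ with $\widehat S(n)\to0$, normed by $\|S\|=\sup_n|\widehat S(n)|$. We identify a pseudofunction with its Fourier series.

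**Theorem 1.** *Suppose that a trigonometric series $S$ converges almost everywhere to $f\in L^1(\mathbb T)$ and is not the Fourier series of $f$. Then $\{x:\sup_N|S_N(x)|=\infty\}$ contains the support of a nonzero pseudofunction.*

**Theorem 2.** *Let $B\subset\mathbb T$ be a Borel set containing the support of no nonzero pseudofunction. For every $S\in PF$ and $\varepsilon>0$ there is $W\in PF$ with $\|W-S\|<\varepsilon$ and $\operatorname{supp}W\subset(\operatorname{supp}S)\setminus B$.*

The difficulty in Theorem 1 is that the sums $S_N(x)$ see only the part of $S$ that is even about $x$. Section 2 controls the odd part on average, on sets of arbitrarily small density. It combines a density increment, a time-frequency stopping time in the tradition of Carleson and Fefferman, and the sawtooth domains of Privalov and Plessner. Section 3 deduces Theorem 1.

Theorem 2 is proved in Section 4 with an infinite game. The game is modelled on the circuit games that Bowler and Carmesin [BC] use to construct infinite matroids. Section 5 deduces Theorems A–C.

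### Standard facts

The dual of $PF\cong c_0$ is the Wiener algebra $A\cong\ell^1$, with pairing $\langle S,g\rangle=\sum\widehat S(n)\widehat g(-n)$. For $g\in A$ and $S\in PF$ we have $gS\in PF$, $\|gS\|\le\|g\|_A\|S\|$, and $\operatorname{supp}(gS)\subset\operatorname{supp}g\cap\operatorname{supp}S$. We use the following published results.

* **(R)** A compact set is an M-set if and only if it contains the support of a nonzero pseudofunction [KL, Ch. II].
* **(K)** If $\sum c_ne^{inx}$ converges almost everywhere, then $c_n\to0$ (Cantor–Lebesgue), and the conjugate series converges almost everywhere (Kuttner, Plessner, Marcinkiewicz–Zygmund) [Zy, Ch. IX §1, Ch. XIV §4]. Hence the sums over $n\ge0$ and over $n<0$ converge separately almost everywhere.
* **(M)** An infinite two-player game of perfect information, on an arbitrary discrete set of moves and with a Borel payoff set, is determined (Martin [Ma]; see [Ke95, 20.5]).
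* **(N)** If analytic sets $A_n$ have empty intersection, there are Borel sets $D_n\supset A_n$ with empty intersection (Novikov; see [Ke95, 28.5]).

## 2. An inequality for partial sums

Intervals may be open, closed or half-open. A set is *$h$-separated* if distinct points of it are at distance at least $h$. In this section $C$ denotes absolute constants, and $\|u\|_\pi=\operatorname{dist}(u,\pi\mathbb Z)$. Note that $|\sin u|\ge\|u\|_\pi/2$.

Fix $0<h\le1$ and an interval $J$ of length at most $1/(10h)$. Fix complex numbers $c_n$ with $|c_n|\le1$, and with $c_n=0$ for $n\notin J$. For intervals $\omega\subset\mathbb R$ put
$$P_\omega(x)=\sum_{n\in\omega}c_ne^{inx},\qquad P^*(x)=\sup_\omega|P_\omega(x)|.$$
Call $x\in\mathbb R$ *admissible* if $|\operatorname{Re}P_\omega(x)|\le1$ for every interval $\omega$.

**Proposition 3.** *Let $X$ be an $h$-separated set of admissible points in an interval of length $2\pi$. Suppose that for each $x\in X$ there is an admissible $x'\in\mathbb R$ with $h/2\le|x-x'|\le h$. Then*
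$$h\sum_{x\in X}P^*(x)\le C\,(h\,\#X)^{1/4}.$$

We use summation by parts in the form
$$\Big|\sum_{n\in\omega}b_ng(n)\Big|\le\sup_{\omega'\subset\omega}\Big|\sum_{n\in\omega'}b_n\Big|\cdot\Big(\sup_\omega|g|+\operatorname{Var}_\omega g\Big),\tag{1}$$
where $\omega'$ runs over intervals. Define
$$\alpha(x,r)=\sup\{|P_\omega(x)|:\ |\omega|\le1/r\}.$$
Then $P^*(x)=\alpha(x,h)$, and for all $r,R>0$,
$$\alpha(x,r)\le\lceil R/r\rceil\,\alpha(x,R).\tag{2}$$

### 2.1. Two admissible points

**Lemma 4.** *Let $x$ and $x+t$ be admissible, with $t\ne0$.*

(i) *If $|\sin t\xi|\ge s>0$ for all $\xi\in\omega$, then $|P_\omega(x)|\le7/s$.*

(ii) *If $|t|\le R$, $M\ge1$ and $\alpha(x,R)\le M$, then $\alpha(x,|t|)\le31M\sqrt{R/|t|}$.*

*Proof.* (i) Write $c_ne^{inx}=p_n+iq_n$ and $p_n'=\operatorname{Re}(c_ne^{in(x+t)})$. Then
$$q_n=p_n\cot nt-p_n'/\sin nt .$$
On $\omega$, both $\cot t\xi$ and $1/\sin t\xi$ have modulus at most $1/s$ and variation at most $2/s$. By (1), $|\sum_{n\in\omega} q_n|\le6/s$, which gives (i).

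(ii) Let $s=\sqrt{|t|/R}\le1$ and $|\omega|\le1/|t|$. Since $\pi-2s>1$, the set $\{\xi\in\omega:\|t\xi\|_\pi<s\}$ is an interval. Its length is at most $2s/|t|$, so it contributes at most $\lceil2/s\rceil M\le3M/s$ to $|P_\omega(x)|$. The rest of $\omega$ consists of at most two intervals. By (i), each contributes at most $14/s$. ∎

### 2.2. The main lemma

**Lemma 5.** *There is an absolute constant $L_0$ with the following property. Let $L\ge L_0$ and $M\ge L^{30}$. Let $Y$ be an $h$-separated set of admissible points in a bounded interval $I_0$, and suppose that*
$$d:=\frac{h\,\#Y}{|I_0|}\ge L^{-1000},\qquad \alpha(x,|I_0|)\le M\quad(x\in Y).$$
*Then there are an interval $I\subset I_0$ and a nonempty set $Y'\subset Y\cap I$ such that*
$$\operatorname{diam}Y'\le L^{-12}|I|,\qquad h\,\#Y'\ge\frac{d|I|}{2L},\qquad \alpha(x,|I|)\le LM\quad(x\in Y').$$

*Proof.* Suppose that the conclusion fails. We reach a contradiction when $L$ is large.

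**Step 1: a stopping time.** Partition $I_0$ by repeated bisection into dyadic intervals, and write $Y_I=Y\cap I$. Call a dyadic interval $I$

* *light* if $h\,\#Y_I<d|I|/2$;
* *loud* if $\alpha(x,|I|)>LM$ for some $x\in Y_I$;
* *concentrated* if some subset of $Y_I$ of diameter at most $L^{-12}|I|$ has at least $\#Y_I/L$ points.

By our supposition, every concentrated interval is light or loud.

Let $\mathcal T$ consist of the dyadic intervals that are contained in no light or loud dyadic interval. Then $I_0\in\mathcal T$, and no member of $\mathcal T$ is concentrated. So each $I\in\mathcal T$ contains at least two points of $Y$. Consequently
$$|I|\ge h,\qquad d|I|/2\le h\,\#Y_I\le2|I|,\qquad\alpha(x,|I|)\le LM\quad(x\in Y_I).\tag{3}$$
In particular $\mathcal T$ is finite. The maximal dyadic intervals outside $\mathcal T$, called *stopping intervals*, partition $I_0$. Each is light or loud, and the light ones contain at most half of $Y$. Thus
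$$\text{at least half of }Y\text{ lies in loud stopping intervals.}\tag{4}$$

**Step 2: resonant frequencies.** Put $\epsilon=L^{-14}$. For $I\in\mathcal T$ let $\ell(I)=1/(L|I|)$ and
$$\mathcal R(I)=\{\xi\in J:\ \|\xi(x-x')\|_\pi\le\epsilon\ \text{ for all }x,x'\in Y_I\}.$$
This set grows when $I$ shrinks. It has three further properties.

**(a)** *If $|\omega|\le L/|I|$ and $\omega\cap\mathcal R(I)=\emptyset$, then $|P_\omega(x)|\le M$ for all $x\in Y_I$.*

Split $\omega\cap J$ into at most $5L/\epsilon$ nonempty intervals of length at most $\epsilon/(4|I|)$. Take a point $\xi$ in one of them. As $\xi\notin\mathcal R(I)$, there is $x'\in Y_I$ with $\|\xi(x'-x)\|_\pi>\epsilon/2$. Then $|\sin\eta(x'-x)|\ge\epsilon/8$ for all $\eta$ in that interval. By Lemma 4(i), the interval contributes at most $56/\epsilon$. The total is at most $280L^{29}\le M$.

**(b)** *If $\xi,\xi'\in\mathcal R(I)$, then either $|\xi-\xi'|<\ell(I)$ or $|\xi-\xi'|>L/|I|$.*

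Otherwise $\eta=\xi-\xi'$ satisfies $1/L\le|\eta||I|\le L$. Fix $x_0\in Y_I$. Every $x\in Y_I$ has $\|\eta(x-x_0)\|_\pi\le2\epsilon$. So $Y_I$ is covered by at most $L$ intervals of length $4\epsilon/|\eta|\le L^{-12}|I|$. Then $I$ is concentrated, a contradiction.

**(c)** *A $1/|I|$-separated set $\Xi\subset\mathcal R(I)$ has at most $40\pi/d$ elements.*

Fix $\xi_0\in J$ and $x_0\in Y_I$, and put $\mu=h\,\#Y_I$. Define
$$g=\sum_{x\in Y_I}e^{2i\xi_0(x-x_0)}\mathbf 1_{[x,x+h)},\qquad G(\xi)=\int_{\mathbb R} g(t)e^{2i(\xi-\xi_0)(t-x_0)}\,dt .$$
By Plancherel's theorem, $\int|G|^2=\pi\mu$. Suppose that $|\xi-\xi_1|\le1/(10|I|)$ for some $\xi_1\in\Xi$. For $t\in[x,x+h)$ the phase of the integrand is
$$2\xi_1(x-x_0)+2(\xi-\xi_1)(x-x_0)+2(\xi-\xi_0)(t-x).$$
This is within $2\epsilon+\frac15+\frac25<1$ of $2\pi\mathbb Z$, so $|G(\xi)|\ge\mu/2$. Hence $\#\Xi\cdot\mu^2/(20|I|)\le\pi\mu$, and (3) gives (c).

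**Step 3: births.** Working down from $I_0$, choose for each $I\in\mathcal T$ a maximal $1/|I|$-separated set $\Xi(I)\subset\mathcal R(I)$ that contains $\Xi(\widehat I)$. Here $\widehat I$ is the parent of $I$, and $\Xi(\widehat{I_0})=\emptyset$. The choice is possible because, by (b), distinct points of $\Xi(\widehat I)$ are more than $L/(2|I|)$ apart. By maximality and (b), every point of $\mathcal R(I)$ is within $\ell(I)$ of a point of $\Xi(I)$.

Call $(H,\xi)$ a *birth* if $H\in\mathcal T$ and $\xi\in\Xi(H)\setminus\Xi(\widehat H)$. Each $\xi\in\Xi(I)$ is born at exactly one $H\supset I$. By (c), a chain of intervals carries at most $40\pi/d$ births. Integrating over $I_0$ gives
$$\sum_{\text{births }(H,\xi)}|H|\le\frac{40\pi}{d}\,|I_0|.\tag{5}$$

For every birth $(H,\xi)$ we have
$$|P_\omega(x)|\le M\qquad\text{if }x\in Y_H\text{ and }\omega\subset[\xi-\ell(H),\xi+\ell(H)].\tag{6}$$
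For $H=I_0$ this follows from the hypothesis of the lemma. For other $H$ it follows from (a) for $\widehat H$, because $\omega$ misses $\mathcal R(\widehat H)$. Indeed, otherwise some point of $\Xi(\widehat H)\subset\Xi(H)$ would lie within $2\ell(H)<1/|H|$ of $\xi$. That point would equal $\xi$, contrary to the definition of a birth.

**Step 4: bad intervals.** For $\xi\in\Xi(I)$ put
$$\omega^+(I,\xi)=[\xi,\xi+\ell(I)],\qquad\omega^-(I,\xi)=[\xi-\ell(I),\xi).$$
Call $I\in\mathcal T$ *$(\xi,\pm)$-bad* if $\xi\in\Xi(I)$ and $|P_{\omega^\pm(I,\xi)}(x)|>LM/10$ for some $x\in Y_I$. Call $I$ *bad* if this holds for some $\xi$ and some sign.

We claim that *every loud stopping interval is contained in a bad interval*. Let $I\in\mathcal T$ be contained in no bad interval, and let $x\in Y_I$. By (2), it suffices to show that $\alpha(x,|I|)\le LM/2$, for then neither child of $I$ is loud.

Let $|\omega|\le1/|I|$. If $\omega$ misses $\mathcal R(I)$, then $|P_\omega(x)|\le M$ by (a). Otherwise $\omega$ lies within $2/|I|$ of some $\xi\in\Xi(I)$, born at $H\supset I$, say. By (a) and (b), the part of $\omega$ outside $[\xi-\ell(I),\xi+\ell(I)]$ contributes at most $2M$ to $|P_\omega(x)|$.

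Now consider $[\xi,\xi+s]$ with $0\le s\le\ell(I)$. If $s\le\ell(H)$, its sum has modulus at most $M$ by (6). Otherwise choose a dyadic $I'$ with $I\subset I'\subset H$ and $\ell(I')\le s\le2\ell(I')$. The interval $I'$ is not bad, and $(\xi+\ell(I'),\xi+s]$ misses $\mathcal R(I')$ by (b). So in both cases
$$|P_{[\xi,\xi+s]}(x)|\le LM/10+M.$$
The same bound holds for $[\xi-s,\xi)$. The sum over any subinterval of $[\xi-\ell(I),\xi+\ell(I)]$ is a sum or difference of at most two sums of these kinds. Therefore $|P_\omega(x)|\le LM/5+4M\le LM/2$, which proves the claim.

Let $\Omega$ be the union of the bad intervals. By (4) and the claim, $\Omega$ contains at least half of $Y$. Applying (3) to the maximal bad intervals, we get
$$|\Omega|\ge d|I_0|/4.\tag{7}$$

**Step 5: an analytic function.** Fix a birth $(H,\xi)$ and a point $x_0\in Y_H$. Define the entire function
$$U(z)=e^{i\xi x_0}\sum_{n\ge\xi}c_ne^{i(n-\xi)z}.$$
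For $I\in\mathcal T$ with $I\subset H$, consider the box
$$Q(I)=\{t+iy:\ \operatorname{dist}(t,I)\le|I|,\ \ |I|/3\le y\le|I|\}.$$
We claim that for every $x\in Y_I$ there is a sign $\kappa=\pm1$ with
$$|U(z)-\kappa P_{\omega^+(I,\xi)}(x)|\le18M\qquad(z\in Q(I)).\tag{8}$$

Write $z=x+w$ and $g(\eta)=e^{i(\eta-\xi)w}$. Then
$$U(z)=e^{i\xi(x_0-x)}\sum_{n\ge\xi}c_ne^{inx}g(n).$$
For $\eta\ge\xi$ we have $|g(\eta)|\le e^{-(\eta-\xi)|I|/3}$ and $|g'(\eta)|\le3|I||g(\eta)|$. Apply (1) on three ranges.

* On $\omega^+(I,\xi)$, both the supremum and the variation of $g-1$ are at most $3/L$. By (3), replacing $g$ by $1$ there costs at most $6M$.
* The interval $(\xi+\ell(I),\xi+L/|I|]$ misses $\mathcal R(I)$ by (b). On it $|g|\le1$ and $\operatorname{Var}g\le9$. By (a), it contributes at most $10M$.
* Split the remaining range into intervals of length $1/|I|$. By (3), these contribute at most $\sum_{k\ge0}4LMe^{-(L+k)/3}\le M$.

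Finally, $e^{i\xi(x_0-x)}$ is within $\epsilon$ of $1$ or $-1$, because $\xi\in\mathcal R(H)$. Replacing it by this sign in the main term costs at most $\epsilon LM\le M$. This proves (8).

From (8), admissibility and (6) we obtain
$$\begin{aligned}|\operatorname{Re}U|&\le19M&&\text{on }Q(I),\text{ for all }I\in\mathcal T\text{ with }I\subset H;\\ |U|&\le19M&&\text{on }Q(H);\\ |\operatorname{Im}U|&\ge LM/10-19M&&\text{on }Q(I),\text{ if }I\subset H\text{ is }(\xi,+)\text{-bad}.\end{aligned}\tag{9}$$

**Step 6: Cauchy's theorem.** Let $\mathcal B$ be the family of maximal $(\xi,+)$-bad subintervals of $H$. Let $3H$ be the closed interval concentric with $H$ of length $3|H|$. For $t\in3H$ define
$$\gamma(t)=\min\Big\{|H|,\ \min_{I\in\mathcal B}\big(|I|+\operatorname{dist}(t,I)\big)\Big\}.$$
This function is piecewise linear, satisfies $|\gamma'|\le1$, and equals $|H|$ at both ends of $3H$.

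Each point $t+i\gamma(t)$ lies in a box $Q(I')$ with $I'\in\mathcal T$ and $I'\subset H$. If $\gamma(t)=|H|$, take $I'=H$. Otherwise $\gamma(t)=|I|+\operatorname{dist}(t,I)$ for some $I\in\mathcal B$, and we take the smallest dyadic $I'\supset I$ with $|I'|\ge\gamma(t)$.

If $t$ is in the middle third of some $I\in\mathcal B$, then $|I|/3\le\gamma(t)\le|I|$, because the members of $\mathcal B$ are disjoint. In that case $t+i\gamma(t)\in Q(I)$.

Put $V=\cos\big(U/(100M)\big)$. On the graph of $\gamma$ write $U/(100M)=a+ib$. By (9), $|a|\le1/5$, and so
$$\operatorname{Re}\big[V\cdot(1+i\gamma')\big]=\cos a\cosh b+\gamma'\sin a\sinh b\ge\tfrac12\cosh b .$$
By Cauchy's theorem, the integral of $V\,dz$ along the graph equals its integral along the segment $3H+i|H|$. That segment lies in $Q(H)$, where $|V|\le2$. Hence
$$\int_{3H}\cosh b\,dt\le12|H|.$$
On the middle third of each $I\in\mathcal B$, (9) gives $|b|\ge L/1000-1/5$. Therefore
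$$\sum_{I\in\mathcal B}|I|\le Ce^{-L/1000}|H|.\tag{10}$$

The same bound holds for the maximal $(\xi,-)$-bad subintervals of $H$. To see this, repeat Steps 5 and 6 with
$$U(z)=e^{-i\xi x_0}\sum_{n<\xi}\overline{c_n}\,e^{i(\xi-n)z}=e^{i\xi(x-x_0)}\sum_{n<\xi}\overline{c_ne^{inx}}\,e^{i(\xi-n)w}.$$
For this function (8) holds with $\overline{P_{\omega^-(I,\xi)}(x)}$ in place of $P_{\omega^+(I,\xi)}(x)$.

Summing (10) over all births and both signs, and using (5), we get $|\Omega|\le Cd^{-1}e^{-L/1000}|I_0|$. With (7) this gives $L^{-2000}\le d^2\le Ce^{-L/1000}$, which is false for large $L$. ∎

### 2.3. Proof of Proposition 3

We may assume that $X\neq\emptyset$ and $L_0\ge62^2$. Put $\sigma=h\,\#X/(2\pi)\le2$ and $L=\max(L_0,\sigma^{-1/1000})$. We first prove that
$$\min_{x\in X}P^*(x)\le C\sigma^{-3/4}.\tag{11}$$

Consider pairs $(Y,I_0)$, where $I_0$ is an interval with $|I_0|\ge h$ and $Y\subset X\cap I_0$. The density $d=h\,\#Y/|I_0|$ of such a pair is at most $2$. Call the pair *controlled* if $d\ge\sigma$ and
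$$\alpha(x,|I_0|)\le M(d):=L^{30}(d/\sigma)^{7/10}\qquad(x\in Y).$$
The set $X$ with its interval of length $2\pi$ is controlled, because $\alpha(x,2\pi)\le\sup|c_n|\le1$.

Apply Lemma 5 to a controlled pair, with $M=M(d)$, to obtain $I$ and $Y'$. If $|I|\le L^{12}h$, then by (2) every $x\in Y'$ satisfies
$$P^*(x)\le2L^{13}M(d)\le2L^{43}(2/\sigma)^{7/10}\le C\sigma^{-3/4},$$
and (11) holds.

Otherwise put $r'=\max(h,\operatorname{diam}Y')\le L^{-12}|I|$ and $d'=h\,\#Y'/r'$. Then
$$\frac{d'}d\ge\frac{|I|}{2Lr'}\ge L^{10}.$$
For each $x\in Y'$ there is an admissible point $x+t$ with $r'/2\le|t|\le r'$. If $\#Y'\ge2$, take the point of $Y'$ farthest from $x$. If $\#Y'=1$, take the point $x'$ from the hypothesis. By Lemma 4(ii),
$$\alpha(x,r')\le\alpha(x,|t|)\le31LM(d)\sqrt{2|I|/r'}\le62L^{3/2}M(d)\sqrt{d'/d}\le M(d').$$
The last step uses $62L^{3/2}\le L^2\le(d'/d)^{1/5}$.

So $Y'$, with a closed interval of length $r'$ containing it, is a controlled pair of density at least $L^{10}d$. Densities never exceed $2$, so after finitely many repetitions the first case occurs. This proves (11).

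Every subset of $X$ satisfies the hypotheses of the proposition. By (11), the $k$-th largest value of $P^*$ on $X$ is therefore at most $C(kh)^{-3/4}$. Summing over $k$ finishes the proof. ∎

## 3. Proof of Theorem 1

Let $S=\sum c_ne^{inx}$ converge almost everywhere to $f\in L^1(\mathbb T)$. By (K) and the Riemann–Lebesgue lemma, $S$ and $T=S-f$ are pseudofunctions.

**Proposition 6.** *Let $F\subset\mathbb T$ be a closed set on which the sums $S_N$ are uniformly bounded. For every $\varepsilon>0$ there is $\psi\in C^\infty(\mathbb T)$, equal to $1$ on a neighbourhood of $F$, with $\|\psi T\|<\varepsilon$.*

*Proof.* After multiplying by a constant, we may assume that $|c_n|\le1$, and that $|S_N|\le1/3$ on $F$ for all $N\ge0$. We also regard $F$ as a periodic subset of $\mathbb R$.

**Step 1: cutoffs.** Fix smooth functions $\theta,\chi:\mathbb R\to[0,1]$ such that $\operatorname{supp}\theta\subset[-1,1]$, $\sum_{j\in\mathbb Z}\theta(t-j)=1$, $\operatorname{supp}\chi\subset[-3,3]$, and $\chi=1$ on $[-2,2]$.

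Let $\delta=2\pi/q$, where $q\ge16$ is a multiple of $4$. For $1\le j\le q$ put $\Delta_j=[(j-1)\delta,(j+1)\delta]$. If $F\cap\Delta_j=\emptyset$, set $\phi_j=0$. Otherwise let $[a_j,a_j+h_j]$ be the convex hull of $F\cap\Delta_j$. When $h_j>0$, set
$$\phi_j(t)=\theta(t/\delta-j)\,\chi\big((t-a_j)/h_j\big).$$
We regard the $\phi_j$ also as functions on $\mathbb T$.

When $h_j=0$, use the same formula with $h_j$ replaced by a number $\rho>0$ so small that $\|\phi_jS\|\le\delta/q$. Such a $\rho$ exists. Indeed, as $\rho\to0$, the Fourier coefficients of $\chi((t-a_j)/\rho)$ stay bounded in $\ell^1$ and tend to $0$ in $\ell^\infty$. So their convolution with a fixed element of $c_0$ tends to $0$ uniformly.

The function $\psi_\delta=\sum_j\phi_j$ equals $1$ on a neighbourhood of $F$. We shall prove that $\psi_\delta T\to0$ weakly in $PF$ as $\delta\to0$. By Mazur's theorem, a convex combination of the $\psi_\delta$ then has the required properties.

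**Step 2: a uniform estimate.** Suppose that $\phi$ is supported within $Ch$ of $x$, and that $|\phi^{(k)}|\le Ch^{-k}$ for $k=0,1,2$. Put $\Phi(\xi)=\frac1{2\pi}\int_{\mathbb R}\phi(x+t)e^{i\xi t}dt$. Then
$$\widehat{\phi S}(m)=e^{-imx}\sum_nc_ne^{inx}\Phi(n-m),\qquad|\Phi(\xi)|+h^{-1}|\Phi'(\xi)|\le\frac{Ch}{(1+h|\xi|)^2},\tag{12}$$
where the bound follows by integrating by parts twice.

We claim that for every $m\in\mathbb Z$ and every set $\mathcal J\subset\{1,\dots,q\}$,
$$\sum_{j\in\mathcal J}|\widehat{\phi_jS}(m)|\le C(\delta\,\#\mathcal J)^{1/4}+\delta.\tag{13}$$

The indices with $h_j=0$ contribute at most $\delta$. For the others, we may treat the real and imaginary parts of $S$ separately, so assume that $c_{-n}=\overline{c_n}$. Let $x\in F$. The sequence $p_n=\operatorname{Re}(c_ne^{inx})$ is even, and
$$|p_0|\le\tfrac13,\qquad\Big|\sum_{n=1}^Np_n\Big|=\tfrac12|S_N(x)-S_0(x)|\le\tfrac13 .$$
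Thus $|\sum_{n\in\omega}p_n|\le1$ for every interval $\omega$. So every point of $F$ is admissible for the restriction of $(c_n)$ to any interval.

Fix $h=2^{1-\nu}\delta$ with $\nu\ge0$ an integer, and fix a residue class modulo $4$. Let $\mathcal J'$ consist of the $j\in\mathcal J$ in this class with $h/2<h_j\le h$. The points $a_j$, $j\in\mathcal J'$, are $h$-separated and lie in an interval of length $2\pi$. Both $a_j$ and $a_j+h_j$ belong to $F$.

For $k\in\mathbb Z$, let $P_k^*$ be the maximal function of Section 2 for the restriction of $(c_n)$ to $\big[m+\frac{k}{10h},\,m+\frac{k+1}{10h}\big)$. By (12), (1) and Proposition 3,
$$\sum_{j\in\mathcal J'}|\widehat{\phi_jS}(m)|\le C\sum_{k\in\mathbb Z}\frac{h}{1+k^2}\sum_{j\in\mathcal J'}P_k^*(a_j)\le C(h\,\#\mathcal J)^{1/4}.$$
Summing over $\nu$ and the four residue classes proves (13).

Since $\phi_j\ge0$ and $\sum\phi_j\le1$, it follows that
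$$\sum_{j\in\mathcal J}|\widehat{\phi_jT}(m)|\le C(\delta\,\#\mathcal J)^{1/4}+\delta+\int_{\bigcup_{j\in\mathcal J}\Delta_j}|f|.\tag{14}$$
In particular, $\sup_\delta\|\psi_\delta T\|<\infty$.

**Step 3: convergence of each coefficient.** Fix $m$. Define a function $G_\delta$ on $\mathbb T$ by $G_\delta=\delta^{-1}|\widehat{\phi_jT}(m)|$ on $[j\delta,(j+1)\delta)$. We show that $G_\delta\to0$ almost everywhere.

If $x\notin F$, then $G_\delta(x)=0$ for small $\delta$. Almost every $x\in F$ is a density point of $F$ and a Lebesgue point of $f$. By (K), we may also assume that both one-sided series converge at $x$, with total sum $f(x)$.

Take such an $x$, and let $j$ be the index with $x\in[j\delta,(j+1)\delta)$. For small $\delta$ we have $h_j\ge\delta$. So (12) applies to $\phi_j$ at the point $x$ with $h=\delta$. Thus $\Phi/\delta$ has uniformly bounded supremum and total variation, and $|\Phi(\xi)-\Phi(0)|\le C\delta^2|\xi|$. Consider the sum
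$$\delta^{-1}\sum_nc_ne^{inx}\big(\Phi(n-m)-\Phi(0)\big).$$
Each term tends to $0$ with $\delta$. By (1), the tails $|n|>n_0$ tend to $0$ as $n_0\to\infty$, uniformly in $\delta$. Hence
$$\widehat{\phi_jS}(m)=e^{-imx}f(x)\Phi(0)+o(\delta).$$
The same formula holds for $\widehat{\phi_jf}(m)$, since $x$ is a Lebesgue point. So $G_\delta(x)\to0$.

Given $\eta>0$, let $\mathcal J_\delta=\{j:|\widehat{\phi_jT}(m)|>\eta\delta\}$. Since $G_\delta\to0$ in measure, $\delta\,\#\mathcal J_\delta\to0$. By (14), these indices contribute $o(1)$ to $\widehat{\psi_\delta T}(m)$. The remaining indices contribute at most $2\pi\eta$. Therefore $\widehat{\psi_\delta T}(m)\to0$.

A bounded sequence in $c_0$ that tends to $0$ in each coordinate is weakly null. This completes the proof. ∎

*Proof of Theorem 1.* By hypothesis $T\ne0$. We remove closed sets one at a time, as in the calibration theorem [KL, DS].

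The sets $F_k=\{x:\sup_N|S_N(x)|\le k\}$, $k\geq1$, are closed. Put $g_0=1$. Given $g_{k-1}\in C^\infty(\mathbb T)$, use Proposition 6 to choose a smooth $\psi_k$, equal to $1$ near $F_k$, with
$$\|g_{k-1}\|_A\,\|\psi_kT\|\le2^{-k-1}\|T\|.$$
Set $g_k=(1-\psi_k)g_{k-1}$. Then $g_kT$ converges in $PF$ to some $W$ with $\|W-T\|\le\|T\|/2$. In particular $W\ne0$.

The supports of the $g_k$ decrease, so $\operatorname{supp}W\subset\operatorname{supp}g_k\subset\mathbb T\setminus F_k$ for every $k$. Hence the partial sums of $S$ are unbounded at every point of $\operatorname{supp}W$. ∎

## 4. Proof of Theorem 2

**The game.** Put $g_0=1$. In round $n=1,2,\dots$, Player I chooses $T_n\in PF$, and then Player II chooses $g_n\in A$. The rules are
$$\langle T_n,g_{n-1}\rangle\ne0,\qquad\langle T_n,g_n\rangle\ne0,\qquad\operatorname{diam}\operatorname{supp}T_n\le2^{-n},\qquad\operatorname{diam}\operatorname{supp}g_n\le2^{-n}.$$

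A smooth partition of unity gives the following observation.

**(L)** If $\langle T,g\rangle\ne0$, then $\langle\theta T,g\rangle=\langle T,\theta g\rangle\ne0$ for some $\theta\in C^\infty(\mathbb T)$ whose support has diameter as small as we please.

In particular, a legal move is always available.

The supports of consecutive moves intersect. So the supports converge to a point $x\in\mathbb T$, the *outcome* of the play. Both supports of round $n$ lie within $4\cdot2^{-n}$ of $x$. Player I wins if $x\in B$, and Player II wins otherwise.

Give the set of moves the discrete topology. Then the outcome is a continuous function of the play, so the payoff set is Borel. By (M), one player has a winning strategy. Fix such a strategy.

**Pseudofunctions attached to positions.** Let $\mathcal P_n$ be the set of positions that follow the strategy and end with the winner's $n$-th move. The *root* is the unique member of $\mathcal P_1$ if I is the winner. If II is the winner, the root is the empty position, which forms $\mathcal P_0$. The *children* of $p\in\mathcal P_n$ are its extensions in $\mathcal P_{n+1}$.

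For $p\in\mathcal P_n$ define
$$V_p=\begin{cases}T_n&\text{if I is the winner},\\ g_nS&\text{if II is the winner},\end{cases}\qquad Z_p=\{\theta V_p:\theta\in C^\infty(\mathbb T)\}.$$

**Claim.** *The space $Z_p$ lies in the norm-closed linear span of the spaces $Z_{p'}$, where $p'$ runs over the children of $p$.*

This closed span is invariant under multiplication by smooth functions. So it is enough to show that it contains $V_p$. If it does not, the Hahn–Banach theorem gives $u\in A$ that annihilates every $Z_{p'}$ and has $\langle V_p,u\rangle\ne0$.

Suppose that I is the winner. Then $\langle T_n,u\rangle\ne0$. By (L), Player II can legally play $g_n=\theta u$ for some smooth $\theta$. The reply $T_{n+1}$ given by the strategy defines a child $p'$. By the rules,
$$0\ne\langle T_{n+1},\theta u\rangle=\langle\theta V_{p'},u\rangle,$$
a contradiction.

Suppose that II is the winner. Then $\langle uS,g_n\rangle=\langle g_nS,u\rangle\ne0$. By (L), Player I can legally play $T_{n+1}=\theta uS$ for some smooth $\theta$. The reply $g_{n+1}$ given by the strategy defines a child $p'$. By the rules,
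$$0\ne\langle\theta uS,g_{n+1}\rangle=\langle\theta V_{p'},u\rangle,$$
again a contradiction. The claim is proved.

**A compact set of plays.** Let $p_*$ be the root, and let $\eta>0$. Start with the set $\{p_*\}$ and the pseudofunction $V_{p_*}$. Using the claim, choose inductively finite sets $\mathcal F_n\subset\mathcal P_n$ and elements $W_n\in\sum_{p\in\mathcal F_n}Z_p$ such that

* every member of $\mathcal F_{n+1}$ is a child of a member of $\mathcal F_n$;
* every member of $\mathcal F_n$ has a child in $\mathcal F_{n+1}$;
* $\|W_{n+1}-W_n\|<2^{-n-1}\eta$.

Then $W_n$ converges in $PF$ to some $W$ with $\|W-V_{p_*}\|<\eta$.

The plays that pass through every $\mathcal F_n$ form an inverse limit of finite sets, and hence a compact set. Let $K$ be the compact set of their outcomes. Every member of $\mathcal F_n$ extends to such a play. So for $n\ge1$ the support of $W_n$ lies within $4\cdot2^{-n}$ of $K$. It follows that $\operatorname{supp}W\subset K$.

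If I were the winner, then $K\subset B$ and $V_{p_*}=T_1\ne0$. Taking $\eta<\|T_1\|$ would give a nonzero pseudofunction with support in $B$, contrary to the hypothesis.

So II is the winner. Then $K\cap B=\emptyset$ and $V_{p_*}=S$. Moreover, every $W_n$ is supported in $\operatorname{supp}S$, and hence so is $W$. Taking $\eta=\varepsilon$ proves Theorem 2. ∎

## 5. Proofs of Theorems A, B and C

A measurable set of positive measure contains a compact M-set. Indeed, it contains a compact set $K$ of positive measure, and $\mathbf 1_K$ is a nonzero pseudofunction.

**Theorems A and C.** Suppose that a series $S$ converges everywhere outside a set $E$ to a finite-valued function $f\in L^1(\mathbb T)$, and that $S$ is not the Fourier series of $f$. We show that $E$ contains a compact M-set.

The set $D=\{x:S_N(x)\not\to f(x)\}$ is measurable and contained in $E$. If $D$ has positive measure, we are done. Otherwise Theorem 1 and (R) give a compact M-set inside $\{x:\sup_N|S_N(x)|=\infty\}\subset D$.

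Taking $f=0$ proves Theorem A. A U-set contains no M-set, so Theorem C follows as well. ∎

**Theorem B.** Suppose that $E\cup\bigcup_nB_n$ is an M-set. By Theorem A and (R), it contains the support of a pseudofunction $W_0$ with $\|W_0\|=1$.

By (R), Theorem 2 applies to each $B_n$. Choose inductively $W_n\in PF$ with
$$\|W_n-W_{n-1}\|<2^{-n-1},\qquad\operatorname{supp}W_n\subset(\operatorname{supp}W_{n-1})\setminus B_n.$$
The limit $W$ has $\|W\|\ge1/2$. Its support lies in $\bigcap_n\operatorname{supp}W_n$, which is contained in $E$. By (R), $E$ is an M-set, a contradiction.

Finally, let $C_n$ be coanalytic U-sets, and suppose that their union is an M-set. By Theorem A it contains a compact M-set $K$. The analytic sets $K\setminus C_n$ have empty intersection. By (N), there are Borel sets $D_n\supset K\setminus C_n$ with empty intersection. The sets $K\setminus D_n\subset C_n$ are then Borel U-sets whose union is $K$. This contradicts the first part. ∎
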